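\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\title[A criterion for gkz-rationality]{\bf A criterion for gkz-rationality and a non-Cayley toric sixfold in ${\mathbb P}^9$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CP}{\mathbb{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\conv}{conv}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
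\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We disprove the conjecture of Cattani, Dickenstein and Sturmfels that every gkz-rational configuration is an essential Cayley configuration, and we replace it by a criterion valid in every dimension and codimension. A configuration with convex hull $P$ is gkz-rational if and only if $P$ has even dimension $2r$, the polytope $rP$ has no interior lattice points, and the toric $g$-number $g_r(P)$ is not zero. We deduce that the conjecture holds for all toric fourfolds and in all odd dimensions, and that it fails in every even dimension from six on. For every essential Cayley configuration, we show that the rational $A$-hypergeometric functions are given, after differentiation, by toric residues.
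\end{abstract}

\maketitle

\section{Introduction}

A configuration $A=\{a_1,\dots,a_n\}\subset\Z^d$ is called {\em gkz-rational} if its discriminant $D_A$ is not a monomial and some rational $A$-hypergeometric function, in the sense of Gel'fand, Kapranov and Zelevinsky \cite{gkz89}, has a pole along $D_A=0$.

Cattani, Dickenstein and Sturmfels \cite{rhf} showed that essential Cayley configurations (cf.\ (\ref{Cayley})) are gkz-rational, and conjectured that there are no others \cite[Conjecture~1.3]{rhf}. They proved this in codimension one and in dimension at most three. Cattani and Dickenstein \cite{planar} settled the case of toric fourfolds in $\CP^6$, and Cattani, Dickenstein and Rodr\'{\i}guez Villegas \cite{bivariate} that of all configurations of codimension two. We know of no further cases in the literature.

Here we show that the conjecture is false. Let
\begin{equation}\label{triangle}
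\Delta(s_1,s_2,s_3)\ =\ s_1^2+s_2^2+s_3^2-2s_1s_2-2s_1s_3-2s_2s_3.
\end{equation}
Then the rational function
\begin{equation}\label{function}
\frac{x_1x_2x_3\,y_1y_2y_3}
{w\,x_1^2x_2^2x_3^2\,y_1y_2y_3-\Delta(x_1^2z_1y_2y_3,\ x_2^2z_2y_1y_3,\ x_3^2z_3y_1y_2)}
\end{equation}
is hypergeometric for a six-dimensional configuration of ten points. Its denominator is the discriminant, and the configuration is not essential Cayley.

What is true in general is Theorem~\ref{criterion}, which characterizes gkz-rationality in arbitrary dimension and codimension. The polytope $P=\conv(A)$ must have even dimension $2r$, and $rP$ must have no interior lattice points. Under these two conditions, $A$ is gkz-rational exactly when a certain Hessian determinant is a non-zero square or, equivalently, when the toric $g$-number $g_r(P)$ does not vanish.

The criterion lets us find the dimensions in which the conjecture holds. It is true in all odd dimensions and for toric fourfolds in any projective space (Theorem~\ref{fourfolds}). It is false in every even dimension $\geq 6$ and in every codimension $\geq 3$ (Theorem~\ref{counter}). In particular, (\ref{function}) is a counterexample of least dimension, least codimension and least number of points. If dimension and codimension are prescribed together, the only pairs that we leave undecided are $(6,m)$ with $m\geq5$. We do not give a list of all the non-Cayley configurations which satisfy the criterion.

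The proof of the criterion rests on a simple module over the Weyl algebra which is common to all $A$-hypergeometric systems with integer parameter. It is the Fourier transform of the intersection cohomology module of the affine toric variety of $A$; see \cite{sw,rw} for this point of view. We describe it by hand, and use intersection cohomology only for the statement about $g_r(P)$. Near the discriminant we study it through the transport equation for principal symbols, which is classical in microlocal analysis \cite{skk}. At a generic point we use the link between hypergeometric series and Stanley--Reisner rings developed by Stienstra \cite{stienstra} and by Borisov and Horja \cite{bh}.

The criterion is proved in \S2 and applied to the conjecture in \S3. In \S4 we show that a gkz-rational configuration has exactly one rational hypergeometric function, up to scalars, in each integer degree of the Euler--Jacobi cone. This proves \cite[Conjecture~5.7]{rhf}, on toric residues, for all essential Cayley configurations. That conjecture was known for Lawrence configurations \cite{binom} and for essential Cayley configurations of codimension two \cite{planar,bivariate}. We end with a direct verification of (\ref{function}) which does not use the criterion.

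\section{Characterization of gkz-rational configurations}

We identify $A=\{a_1,\dots,a_n\}\subset\Z^d$ with the matrix whose columns are the $a_i$. Its {\em dimension} is $d-1$ and its {\em codimension} is $n-d$.

\begin{assumption}\label{standing}
The points of $A$ are distinct, lie on a hyperplane which misses the origin, and generate $\Z^d$. Moreover, $d\geq2$.
\end{assumption}

Thus lattice points always refer to the lattice generated by the configuration at hand. In this section we choose coordinates in which $a_i=(1,\bar a_i)$ and $\bar a_1=0$, and we put $P=\conv\{\bar a_1,\dots,\bar a_n\}\subset\R^{d-1}$. A vector $c=(c_0,\bar c)\in\Z^d$ has {\em height} $c_0$. We call it {\em interior} if it lies in the interior of the cone $\R_{\geq0}A$. The polytope $rP$ has no interior lattice points if and only if all interior vectors have height greater than $r$. Let
$$\LL=\{\nu\in\Z^n: A\nu=0\},\qquad L=\LL\otimes\C .$$

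\begin{definition}
Let $\DD=\C\langle x_1,\dots,x_n,\partial_1,\dots,\partial_n\rangle$ be the Weyl algebra and $\theta_i=x_i\partial_i$. For $\alpha\in\C^d$, the left ideal $H_A(\alpha)\subset\DD$ is generated by the toric operators $\partial^u-\partial^v$, where $u,v\in\N^n$ and $Au=Av$, and by the Euler operators, which are the entries of $A\theta-\alpha$. Its solutions are the {\em $A$-hypergeometric functions of degree} $\alpha$. An element of a $\DD$-module is {\em stable} if no monomial $\partial^v$ annihilates it.
\end{definition}

A non-zero rational $A$-hypergeometric function has degree in $\Z^d$. The irreducible factors of its denominator are discriminants $D_{A'}$, where $A'$ is the set of points of $A$ on a face of $P$ \cite{gkz89,gkzbook}.

\begin{definition}
For $\ell\in\C^n$ let $G(\ell)=\sum_i\ell_i\,\bar a_i\bar a_i^{\,T}$. The {\em cuspidal form} $h_A$ is the restriction of $\det G(\ell)$ to $L$.
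\end{definition}

The name is due to Forsg{\aa}rd \cite{forsgard}. The form $h_A$ has degree $d-1$, and a change of coordinates multiplies it by a non-zero constant. The discriminantal variety $\nabla_A$ is the closure of the image of
$$\psi\colon L\times(\C^*)^{d-1}\to\C^n,\qquad \psi(\ell,t)=(\ell_i\,t^{-\bar a_i})_i .$$
The kernel of $d\psi$ at $(\ell,t)$ is isomorphic to that of $G(\ell)$. Hence $\nabla_A$ is a hypersurface, that is $D_A\neq1$, if and only if $h_A\neq0$. In this case the tangent hyperplane at a general point $\psi(\ell,t)$ is $\sum t^{\bar a_i}dx_i=0$. It determines $t$, so $\psi$ is birational onto $\nabla_A$. It also shows that $D_A$ involves all the variables.

We write $g_j(P)$ for Stanley's toric $g$-numbers, which depend only on the face lattice of $P$; see \cite{braden}. Our main result is the following.

\begin{theorem}\label{criterion}
The following are equivalent:
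\begin{itemize}
\item[a)] $A$ is gkz-rational.
\item[b)] $A$ has even dimension $2r$, the polytope $rP$ has no interior lattice points, and $h_A$ is the square of a non-zero complex polynomial.
\item[c)] $A$ has even dimension $2r$, the polytope $rP$ has no interior lattice points, and $g_r(P)\neq0$.
\end{itemize}
If they hold then, for each interior $c$, there is a rational $A$-hypergeometric function of degree $-c$ whose denominator is exactly $D_A^{\,c_0-r}$.
\end{theorem}

\begin{corollary}\label{heredity}
\begin{itemize}
\item[i)] No configuration of odd dimension is gkz-rational.
\item[ii)] Gkz-rationality depends only on the lattice polytope $P$.
\item[iii)] Let $A$ be gkz-rational, and let $A'\subset A$ have the same dimension as $A$. If $h_{A'}\neq0$, in particular if $A'$ contains a circuit of full dimension, then $A'$ is gkz-rational.
\end{itemize}
\end{corollary}

\begin{proof}
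Parts i) and ii) are clear from c). An interior vector for $A'$ is interior for $A$. Up to a constant, $h_{A'}$ is the restriction of $h_A$ to the relations supported on $A'$. So b) passes from $A$ to $A'$ when $h_{A'}\neq0$. Finally, the discriminant of a circuit is a binomial, so its cuspidal form is not zero.
\end{proof}

We prove Theorem~\ref{criterion} by means of five lemmas. For $c\in\Z^d$, let $\NN_c$ be the space of polynomial functions on $\{u\in\C^n:Au=-c\}$. The formulas
$$(\partial_ip)(u)=p(u+e_i),\qquad (x_ip)(u)=u_i\,p(u-e_i)$$
make $\NN=\bigoplus_c\NN_c$ a $\DD$-module. On it each $\partial_i$ acts bijectively, and $\theta_i$ acts as multiplication by $u_i$. The constant function $1_c\in\NN_c$ is annihilated by $H_A(-c)$, and $\partial^v1_c=1_{c+Av}$. The word {\em homogeneous} will refer to the grading $\deg x_i=-\deg\partial_i=a_i$. Part i) of the first lemma is a version of \cite[Corollary~4.5.13]{sst}.

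\begin{lemma}\label{simple}
Let $\mu$ be an element of a $\DD$-module with $H_A(-c)\mu=0$.
\begin{itemize}
\item[i)] If $c$ is interior, then $\mu\in\DD\partial^v\mu$ for all $v\in\N^n$.
\item[ii)] If $\mu$ is stable, then $\mu\mapsto1_c$ defines a surjection $\DD\mu\to\DD1_c$ whose kernel contains no stable element.
\item[iii)] The module $\Sm=\DD1_c$ is the same for all interior $c$. It is simple, and it is contained in $\DD1_{c'}$ for every $c'\in\Z^d$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Passing to $\DD\mu/\DD\partial^v\mu$, we must show that $\partial^v\mu=0$ implies $\mu=0$. Suppose $\mu\neq0$. Among the non-zero elements $\mu'=\partial^w\mu$, choose one for which $J=\{j:\partial_j\mu'=0\}$ is maximal. Then no monomial in the $\partial_i$, $i\notin J$, annihilates $\mu'$. If $\sum_{i\notin J}a_i$ were interior, a positive multiple of it would lie in $Av+\N A$, and a toric operator would give such a monomial. So some non-zero linear form $\phi$ is non-negative on $A$ and vanishes at $a_i$ for all $i\notin J$. The operator $\sum\phi(a_j)\theta_j$ annihilates $\mu'$. But it acts on $\mu'$ as the scalar $-\phi(c+Aw)<0$, a contradiction.

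ii) Since $\mu$ and $1_c$ are eigenvectors of the Euler operators, their annihilators are homogeneous. Let $U\in\DD$ be homogeneous. For large $v$ we can write $\partial^vU=\sum_wp_w(\theta)\partial^w$, where $Aw$ is the same for all terms. Hence
$$\partial^vU\equiv p(\theta)\partial^w\pmod{H_A(-c)}$$
for some polynomial $p$ and some $w$. The element $\partial^vU1_c$ is the restriction of $p$ to $\{Au=-c-Aw\}$.

If $U1_c=0$, this restriction vanishes. Then $\partial^vU\in H_A(-c)$, and $U\mu$ is not stable. Suppose instead that $U1_c\neq0$. Multiplying on the left by a toric operator $\partial^{v'}-\partial^{v''}$ replaces $p(\theta)\partial^w$ by $(p(\theta+v')-p(\theta+v''))\partial^{w+v'}$. If the restriction of $p$ is not constant, a suitable choice lowers its degree by exactly one. Repeating, we find a monomial in the $\partial_i$ in $\DD U+H_A(-c)$. As $\mu$ is stable, $U\mu\neq0$.

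iii) Let $c$ be interior. Since $\Z A=\Z^d$, we have $\partial^v1_c=\partial^{v'}1_{c'}$ for some $v,v'$. By i), $\DD1_c\subset\DD1_{c'}$. If $M$ is a proper submodule of $\Sm$, the class of $1_c$ in $\Sm/M$ is stable by i). By ii), the identity of $\Sm$ factors through $\Sm/M$, so $M=0$.
\end{proof}

For an irreducible polynomial $q$, let $\BB_q=\C(x)/\C[x]_{(q)}$ be the $\DD$-module of polar parts along $q=0$.

\begin{lemma}\label{lifting}
\begin{itemize}
\item[i)] A polynomial which annihilates some $1_c$ vanishes on $\nabla_A$.
\item[ii)] Suppose that $\Sm$ embeds in $\BB_q$. Then $q=D_A$ up to a scalar. For each interior $c$, the image of $1_c$ is the class of an $A$-hypergeometric function $f\in\C[x,1/q]$ of degree $-c$. In particular, $A$ is gkz-rational.
\end{itemize}
\end{lemma}

\begin{proof}
i) We may assume that the polynomial $p$ is homogeneous. Then $p(x)1_c$ is the restriction to a translate of $L$ of $p(u)$ plus terms of lower degree. If it is zero, $p$ vanishes on $L$. By homogeneity it vanishes on the image of $\psi$.

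ii) The submodule $\C[x,1/q]/\C[x]$ meets every non-zero submodule of $\BB_q$, so it contains $\Sm$. If $x_i$ did not occur in $q$, then $\partial_i$ would be locally nilpotent on it, whereas $\partial_i$ is injective on $\Sm$. So $q$ involves all the variables.

The polynomials annihilating $1_c$ form a homogeneous ideal generated by a power of $q$. Hence $q$ is homogeneous, and $1_c$ is the class of a homogeneous $f\in\C[x,1/q]$ of degree $-c$. A toric operator sends $f$ to a polynomial of negative total degree, that is, to zero. So $f$ is $A$-hypergeometric and $q$ is the discriminant of a face. This face must be $P$.
\end{proof}

For the next two lemmas we assume $h_A\neq0$, and we write $\BB=\BB_{D_A}$. Let $\OO$ be the completion of $\C[x]_{(D_A)}$. Through $\psi$, its residue field $K$ is the field of rational functions of $(\ell,t)\in L\times(\C^*)^{d-1}$. By Hensel's lemma, $t$ lifts uniquely to a solution $t\in(\OO^*)^{d-1}$ of $\sum x_it^{\bar a_i}\bar a_i=0$. In $\OO$ we put
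$$\xi_i=t^{\bar a_i},\quad \ell_i=x_i\xi_i,\quad \varepsilon=\sum_i\ell_i,\quad G=G(\ell),\quad h=\det G.$$
Then $h$ is a unit with residue $h_A$, and $\varepsilon$ has residue zero. Implicit differentiation gives
\begin{equation}\label{implicit}
\partial_j\log t=-\xi_j\,G^{-1}\bar a_j,\qquad \partial_j\varepsilon=\xi_j .
\end{equation}
In particular $\partial_1t=0$ and $\partial_1\varepsilon=1$, so $\varepsilon$ is a uniformizer. The derivations $\eta_j=\partial_j-\xi_j\partial_1$ commute with $\varepsilon$ and with $\partial_1$.

Let $E_0,\dots,E_{d-1}$ be the entries of $A\theta$, and put $\delta_\nu=\sum\nu_j\xi_j^{-1}\partial_j=\sum\nu_j\xi_j^{-1}\eta_j$ for $\nu\in\LL$. By (\ref{implicit}),
\begin{equation}\label{fields}
\begin{array}{llll}
\delta_\nu\ell=\nu, & \delta_\nu t=0, & \delta_\nu\varepsilon=0, &\\
E_0\ell=\ell, & E_0t=0, & E_0\varepsilon=\varepsilon, &\\
E_j\ell=0, & E_j\log t=-e_j, & E_j\varepsilon=0 & (j\geq1).
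\end{array}
\end{equation}
Thus the $\delta_\nu$ and $E_1,\dots,E_{d-1}$ lie in $\bigoplus_{j\geq2}\OO\eta_j$, and they induce $n-1$ independent derivations of $K$. By Nakayama's lemma they generate this module.

Let $M$ be a module over the ring $\OO\langle\partial\rangle$ of differential operators in which every element is annihilated by a power of $\varepsilon$; an example is $\BB$. The {\em order} of $\mu\in M$ is the least $k$ with $\varepsilon^k\mu=0$. If $\mu\neq0$ has order $k$, then
\begin{equation}\label{raise}
\varepsilon^k\partial_i\mu=-k\,\xi_i\,\varepsilon^{k-1}\mu .
\end{equation}
So each $\partial_i$ raises the order by exactly one, and is injective on $M$.

\begin{lemma}\label{transport}
Let $\mu\in M$ have order $k\geq1$ and satisfy $H_A(-c)\mu=0$. Then $\mu'=\varepsilon^{k-1}\mu$ satisfies
$$\delta_\nu\mu'=-\frac{\delta_\nu h}{2h}\,\mu',\quad E_0\mu'=(k-1-c_0)\mu',\quad E_j\mu'=-\bar c_j\mu'\ \ (j\geq1).$$
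\end{lemma}

\begin{proof}
The last two equations follow from (\ref{fields}). Let $u\in\N^n$ and write $Au=(N,\bar u)$. Substituting $\partial_j=\xi_j\partial_1+\eta_j$ and using (\ref{implicit}), we obtain by induction on $N$
$$\partial^u=\xi^u\Bigl(\partial_1^N+\Bigl(\sum_iu_i\xi_i^{-1}\eta_i+\kappa_u\Bigr)\partial_1^{N-1}\Bigr)+\cdots,$$
where
$$\kappa_u=\frac12\sum_iu_i\,\bar a_i^{\,T}G^{-1}\bar a_i-\frac12\,\bar u^{\,T}G^{-1}\bar u .$$
The dots stand for terms $U_j\partial_1^j$ with $j\leq N-2$ and $U_j$ commuting with $\varepsilon$. If $\nu=u-v\in\LL$, then
$\kappa_u-\kappa_v=\frac12{\rm tr}(G^{-1}G(\nu))=\delta_\nu h/2h$. Therefore
$$\partial^u-\partial^v=\xi^u\Bigl(\delta_\nu+\frac{\delta_\nu h}{2h}\Bigr)\partial_1^{N-1}+\cdots .$$
Apply this to $\mu$ and multiply by $\varepsilon^{k+N-2}$. The omitted terms give zero. By (\ref{raise}), $\varepsilon^{k+N-2}\partial_1^{N-1}\mu$ is a non-zero constant times $\mu'$.
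\end{proof}

\begin{lemma}\label{square}
\begin{itemize}
\item[i)] Let $\mu\in\BB$ be non-zero, with $H_A(-c)\mu=0$. Then $d=2r+1$ and $h_A=Q^2$ for a polynomial $Q$. The order of $\mu$ is $c_0-r$, and its leading term is a constant times $t^{\bar c}\,Q(\ell)^{-1}\varepsilon^{\,r-c_0}$.
\item[ii)] If $h_A=Q^2$ and $\Sm$ is a torsion $\C[x]$-module, then $\Sm$ embeds in $\BB$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Write $\mu'=g/\varepsilon$ with $g\in K^*$. By Lemma~\ref{transport} and (\ref{fields}), $g=t^{\bar c}g_0(\ell)$, where $g_0$ is a rational function on $L$ of degree $k-c_0$ and $g_0^2h_A$ is constant. Hence $1/g_0$ is a polynomial, and $2(c_0-k)=d-1$.

ii) Let $M=\C[x]_{(D_A)}\otimes_{\C[x]}\Sm$. Each element of $M$ is annihilated by a power of $D_A$, so $M$ is an $\OO\langle\partial\rangle$-module as above. Let $c$ be interior. By Lemma~\ref{lifting}~i), the image $\mu$ of $1_c$ in $M$ is not zero. Since $\Sm$ is simple, $\Sm\subset M$.

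By Lemma~\ref{transport}, the non-zero element $\mu''=Q(\ell)t^{-\bar c}\mu'$ is annihilated by $\varepsilon$, by the $\delta_\nu$ and by $E_1,\dots,E_{d-1}$. It is therefore annihilated by all the $\eta_j$. Modulo the left ideal generated by the $\eta_j$, every operator has the form $\sum\partial_1^{\,j}g_j$ with $g_j\in\OO$. By (\ref{raise}), such an operator annihilates $\mu''$ if and only if all the $g_j$ are divisible by $\varepsilon$. The same is true of the generator $1/\varepsilon$ of $\BB$. Hence $\OO\langle\partial\rangle\mu''\cong\BB$. Clearing denominators, we see that this submodule of $M$ meets $\Sm$, so it contains $\Sm$.
\end{proof}

It remains to see when $\Sm$ is a torsion module. The polytopes in the next lemma are those called trivially thin in \cite{thin}. The lemma reflects the vanishing of the lowest weight part of the cohomology of a generic hypersurface with Newton polytope $P$ (cf.\ \cite{batyrev}). We give a proof by series, in the spirit of \cite{stienstra,bh}.

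\begin{lemma}\label{torsion}
If every interior vector has height greater than $d/2$, then $\Sm$ is a torsion $\C[x]$-module.
\end{lemma}

\begin{proof}
Choose $N\in\N$ such that every coset of $\LL$ in $\LL\otimes\R$ meets $[-N,N]^n$. Put $c=\sum a_i$ and $v=(N+1,\dots,N+1)$. We shall show that $\partial^v$ annihilates all local solutions of $H_A(Nc)$. At a generic point these solutions form the dual of the fiber of $\DD/H_A(Nc)$. It will follow that $q\,\partial^v\in H_A(Nc)$ for some polynomial $q\neq0$. Then $q1_c=q\,\partial^v1_{-Nc}=0$, which suffices because the torsion elements form a $\DD$-submodule.

Fix a generic $w\in\R^n$. By \cite[Theorems~2.4.11 and 2.5.16]{sst}, the solutions on a suitable open set have a basis of convergent series
$$\varphi=\sum_{u\in u^*+\LL}x^u\,p_u(\log x),\qquad Au^*=Nc,$$
where the $p_u$ are polynomials and $w\cdot(u-u^*)$ is bounded below on $\{u:p_u\neq0\}$. By the choice of $N$, we may assume that all the $u^*_i$ have non-negative real part. Put
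$$p=p_{u^*},\qquad \tau=\{i:u_i^*\notin\Z\},\qquad I(u)=\{i:u_i\in\Z_{<0}\}.$$
Let $\vartheta_i$ denote differentiation with respect to $\log x_i$, and $\vartheta^I=\prod_{i\in I}\vartheta_i$. Then $\partial_i(x^up_u)=x^{u-e_i}(u_i+\vartheta_i)p_u$, and $s+\vartheta_i$ is invertible on polynomials when $s\neq0$. Comparing coefficients in the toric equation attached to $u-u^*$ therefore gives
\begin{equation}\label{coefficients}
p_u=U_u\,\vartheta^{I(u)}p,
\end{equation}
with $U_u$ an invertible power series in the $\vartheta_i$. The Euler equations say that the entries of $A\vartheta$ annihilate $p$.

Let $\TT$ be the regular triangulation of $A$ defined by $w$. Suppose that $I\cap\tau=\emptyset$ and that $I\cup\tau$ is not a face of $\TT$. By Farkas' lemma there is $\nu\in\LL$ with $w\cdot\nu<0$ and $\nu_i\geq0$ for $i\notin I\cup\tau$. For $u=u^*+j\nu$ with $j$ large, we have $p_u=0$ and $I(u)\subset I$. Hence $\vartheta^Ip=0$.

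Now assume that $\partial^v\varphi\neq0$. By (\ref{coefficients}), there is $u$ such that $\vartheta^Ip\neq0$ for $I=I(u-v)$. So $I\cup\tau\in\TT$, and $\vartheta^I$ is non-zero in the Stanley--Reisner ring of the star of $\tau$ modulo $A\vartheta$. The star is a ball, and $A\vartheta$ is a linear system of parameters. The Hilbert series of this quotient is thus the $h$-polynomial $h_\tau(z)$ of the link of $\tau$ \cite{stanley}. Therefore $\deg h_\tau\geq|I|$.

Since $A(u-v)=-c$ and the $a_i$, $i\in\tau$, are independent, $u$ is rational. If braces denote fractional parts, $\gamma=\sum_{i\in\tau}\{u_i\}a_i$ lies in $\Z^d$. No facet of $P$ contains the face $I\cup\tau$. Indeed, the inner normal $\phi$ of such a facet would give $\phi(-c)=\sum_{i\notin I\cup\tau}(u_i-v_i)\phi(a_i)\geq0$. So $\gamma+\sum_{i\in I}a_i$ is interior, and $\gamma_0+|I|>d/2$.

By a theorem of Betke and McMullen \cite{bm}, the numerator of the Ehrhart series of $P$ is
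$$h^*_P(z)=\sum_{\sigma\in\TT}h_\sigma(z)\sum_{\beta}z^{\beta_0}.$$
Here $\sigma$ runs over all faces, including the empty one, and $\beta$ over the lattice vectors $\sum_{i\in\sigma}\lambda_ia_i$ with $0<\lambda_i<1$. All terms have non-negative coefficients, so $\deg h_P^*\geq\gamma_0+|I|>d/2$. But by Ehrhart reciprocity $d-\deg h^*_P$ is the least height of an interior vector. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Assume a). Then $h_A\neq0$, and the polar part of a rational solution is a non-zero $\mu\in\BB$ annihilated by some $H_A(-c')$. By Lemma~\ref{square}~i), $d=2r+1$ and $h_A$ is a square. Every non-zero element of $\BB$ is stable, so Lemma~\ref{simple} gives $\Sm\subset\DD1_{c'}\cong\DD\mu\subset\BB$. For each interior $c$, the image of $1_c$ has order $c_0-r$, which must be positive. This proves b). The last assertion of the theorem follows from Lemma~\ref{lifting}~ii).

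Conversely, b) implies a) by Lemmas~\ref{torsion}, \ref{square}~ii) and \ref{lifting}~ii).

To compare with c), we may assume that $d=2r+1$ and that $rP$ has no interior lattice points. Then $\Sm$ is a torsion module. A non-zero map $\Sm\to\C(x)/\C[x]$ induces an embedding in some $\BB_q$. By Lemma~\ref{lifting}~ii) and the first paragraph, a) is therefore equivalent to the non-vanishing of
$$\Hom_\DD(\Sm,\C(x)/\C[x])\ =\ \Ext^1_\DD(\Sm,\C[x]).$$
The equality holds because $\C(x)$ has no torsion, and an extension of $\Sm$ by $\C(x)$ is split by its torsion submodule.

Now apply the Fourier transform, which turns the $\partial_i$ into coordinates. Then $\C[x]$ becomes the simple module supported at the origin. Let $T\subset(\C^*)^n$ be the $d$-dimensional subtorus defined by the toric operators. The module $\NN$ becomes a module on $(\C^*)^n$. There it is generated by $1_0$, which is annihilated by the ideal of $T$ and has integer weight for $T$. So $\NN$ becomes the direct image of the structure sheaf of $T$ (cf.\ \cite{sw}), and its simple submodule $\Sm$ becomes the minimal extension.

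By the Riemann--Hilbert correspondence \cite{htt}, our $\Ext$ group is dual to the stalk at the origin of the cohomology sheaf in degree $-1$ of the perverse sheaf $IC(\overline T)$. This stalk is the local intersection cohomology of $\overline T$ in degree $d-1=2r$. It does not change under normalization. By \cite{dl,fieseler}, the local intersection cohomology of ${\rm Spec}\,\C[\R_{\geq0}A\cap\Z^d]$ at the fixed point has dimension $g_j(P^*)$ in degree $2j$, where $P^*$ is the polar polytope. Finally, by a theorem of Kalai \cite{braden}, $g_j(P^*)=0$ if and only if $g_j(P)=0$.
\end{proof}

\section{Classification of four dimensional configurations and counterexamples}

A configuration is {\em essential Cayley} if it is affinely equivalent to
\begin{equation}\label{Cayley}
\{e_0\}\times A_0\ \cup\ \cdots\ \cup\ \{e_r\}\times A_r\ \subset\ \Z^{r+1}\times\Z^r,
\end{equation}
where $\dim\sum_{j\in I}A_j\geq|I|$ for all $I\subsetneq\{0,\dots,r\}$. In particular, each $A_j$ has at least two points. A gkz-rational configuration is known to be essential Cayley in the following cases:
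\begin{itemize}
\item dimension at most three, or codimension one \cite{rhf};
\item seven points in dimension four \cite{planar};
\item codimension two \cite{bivariate}.
\end{itemize}
In this section we prove two theorems.

\begin{theorem}\label{fourfolds}
Every gkz-rational configuration of dimension four is essential Cayley.
\end{theorem}

\begin{theorem}\label{counter}
There is a gkz-rational configuration of dimension $2r$ and codimension $m$ which is not essential Cayley whenever $r=3$ and $m\in\{3,4\}$, or $r\geq4$ and $m\geq3$.
\end{theorem}

With Corollary~\ref{heredity}~i) and the cases just recalled, they give the following.

\begin{corollary}
Conjecture~1.3 of \cite{rhf} holds in a given dimension if and only if that dimension is odd or at most four. It holds in a given codimension if and only if that codimension is at most two. A smallest counterexample has ten points.
\end{corollary}

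We regard $\C^n$ as the algebra of functions on $A$, and denote by $R\subset\C^n$ the row span of $A$. For a subspace $W$, we write $W^j$ for the span of the products of $j$ of its elements. If $\ell\in L=R^\perp$, then $G(\ell)$ is the matrix of the form $(v,v')\mapsto\sum\ell_iv_iv'_i$ on $V=R/\C\one$. So if $\one\in W\subset R$, then $W/\C\one$ is isotropic for all the $G(\ell)$ exactly when $W^2\subset R$.

A subalgebra of $\C^n$ containing $\one$ is spanned by the indicator functions $\one_J$ of the parts of a partition. Let $b_1,\dots,b_n$ be a {\em Gale dual} of $A$, that is, the coordinate functions on $L$. Then $\one_J\in R$ if and only if $\sum_{j\in J}b_j=0$.

\begin{lemma}\label{algebra}
Let $A$ have dimension $2r$ and $h_A\neq0$.
\begin{itemize}
\item[i)] No non-constant $v\in R$ satisfies $vR\subset R$. In particular, no element of $R$ is supported at exactly one point.
\item[ii)] A subalgebra of $\C^n$ with $\one\in W\subset R$ has dimension at most $r+1$. There is one of dimension $r+1$ if and only if $A$ is essential Cayley.
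\end{itemize}
\end{lemma}

\begin{proof}
Choose $\ell\in L$ with $G(\ell)$ non-degenerate. An element as in i) would lie in its kernel. A subalgebra gives an isotropic subspace of $V$, whence the bound in ii).

Clearly (\ref{Cayley}) provides a subalgebra of dimension $r+1$. Conversely, let $\one_{J_0},\dots,\one_{J_r}$ span one. These functions define a surjection $\Z^d\to\Z^{r+1}$, and a splitting of it puts $A$ in the form (\ref{Cayley}). Any $r$ of the $\one_{J_j}$ are independent in $V$. So are their images $\sum_{i\in J_j}\ell_ia_i$ under $G(\ell)$. The $j$-th image is parallel to the affine span of $A_j$, so the configuration is essential.
\end{proof}

In the next three lemmas $A$ is gkz-rational of dimension four. Suppose that a subset of seven points has dimension four and non-zero cuspidal form. By Corollary~\ref{heredity}~iii) and \cite{planar}, it is essential Cayley. Its three parts then have $2$, $2$ and $3$ points.

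\begin{lemma}\label{plane}
There is a subspace $W$ of dimension three with $\one\in W$ and $W^2\subset R$.
\end{lemma}

\begin{proof}
We must find a line common to the quadric surfaces $G(\ell)$ in $\CP(V)=\CP^3$. Suppose that there is none. Fix a smooth member $G_0$ of this linear system.

For any member $G$, the operator $S=G_0^{-1}G$ is self-adjoint for $G_0$. Its characteristic polynomial is a square, because $h_A$ is. An eigenspace of dimension at least two contains an isotropic vector. A one-dimensional eigenspace for a multiple eigenvalue $\lambda$ lies in the image of $S-\lambda$, so it is isotropic too. Thus $S$ has an isotropic eigenvector $v$. The same argument on $v^\perp/v$ gives an $S$-invariant isotropic plane. Hence every curve $G\cap G_0$ contains a line.

These curves form a linear system of bidegree $(2,2)$ on $G_0\cong\CP^1\times\CP^1$, and its fixed part contains no line. By Bertini's theorem, the general member of the moving part is irreducible or is composed with a pencil. As it contains a line, it is a union of lines of one ruling. It follows that the fixed part is a twisted cubic $C$ and that the moving part is the whole ruling. So the $G(\ell)$ form the net of quadrics through $C$, and $\dim R^2=5+3=8$. Recall that the singular members of this net form a smooth conic, and that each is a cone of rank three with vertex on $C$.

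We claim that $n=8$. Let $\ell\perp R^2$. The partial derivatives of the cubic form $\sum\ell_iv_i^3$ on $V$ are multiples of the quadrics $G(\ell v')$, with $v'\in R$ and $\ell v'\in L$. So the cubic is singular along $C$. It then vanishes on all secants of $C$, and hence identically. Thus $R^3=R^2$, and $R^2$ is a subalgebra. It separates the points of $A$, so $R^2=\C^n$. In particular, $\CP(L)$ is identified with the net.

Let $v\in R$ be non-zero and supported in a set $J$ of three indices. The $b_j$, $j\in J$, are dependent, so some non-zero $\ell\in L$ vanishes on $J$. Then $v$ is the vertex of $G(\ell)$. It lies on $C$, and so $v^2\in R$.

Call a set $J$ of three indices a {\em triple} if $\one_J\in R$, and fix an index $i$. By the last paragraph, distinct triples containing $i$ give distinct points of the conic on the line $\ell_i=0$. So there are at most two of them.

On the other hand, $A\setminus\{a_i\}$ has dimension four by Lemma~\ref{algebra}~i). Its cuspidal form is not zero, since the conic contains no line. So it is essential Cayley. Let $v,v'\in R$ extend the indicator functions of its two parts of size two. Then $v^2-v$ lies in $R$ and vanishes off $a_i$, so it is zero. Thus $v$, and likewise $v'$, is an indicator function. If $vv'=0$, then $v$ and $v'$ span a line common to all the quadrics. So $v_i=v'_i=1$, and we have found two triples containing $i$.

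Each of the eight indices thus lies in exactly two triples. This is absurd, because $3$ does not divide $16$.
\end{proof}

Fix $W$ as in Lemma~\ref{plane}. It defines a map from $A$ onto a set $\Omega\subset\C^2$ not contained in a line. The conics through $\Omega$ form a vector space of dimension $6-\dim W^2$.

\begin{lemma}\label{pencil}
If $\dim W^2=4$, then $A$ is essential Cayley.
\end{lemma}

\begin{proof}
If $\Omega$ had only four points, $W^2$ would be a subalgebra of dimension four, against Lemma~\ref{algebra}. So a pencil of conics passes through at least five points. By B\'ezout's theorem, $\Omega$ consists of at least four points on a line and one point off it. The indicator functions of the two corresponding parts of $A$ lie in $W$, and we can write
$$A=\{e_0\}\times A'\ \cup\ \{e_1\}\times A'',\qquad A',A''\subset\Z^3,$$
where $A''$ is the fiber over the single point. The space $W^2$ is spanned by $\one_{A'},\one_{A''},v,v^2$, where $v$ vanishes on $A''$ and takes at least four values on $A'$.

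By Lemma~\ref{algebra}~i), $A''$ has at least two points. Their differences lie on the line $U$ annihilated by $W^2$. So $U$ is rational, and $\conv(A'')$ is a lattice segment parallel to $U$. The affine functions on the image $\bar A'$ of $A'$ in the plane $\R^3/U$ are spanned by $1,v,v^2$. Hence $\bar A'$ has at least four points, no three of them collinear. Moreover $A'$ has dimension three. Otherwise the two parts of $A$ would span complementary subspaces, and we would have $\one_{A'}R\subset R$.

Suppose that $\conv(\bar A')$ has an interior lattice point. The fiber over it of the interior of $\conv(A')+\conv(A'')$ is an open segment of lattice length greater than one. So it contains a lattice point $y$. Then $(1,1,y)$ is an interior vector of height two, which contradicts Theorem~\ref{criterion}.

A lattice polygon without interior lattice points has lattice width one or is twice a unimodular triangle \cite{bn}. In the second case a fourth point of $\bar A'$ would be collinear with two vertices. So $\bar A'$ lies on two parallel lines. This splits $A'$ into two parts whose indicator functions lie in $R$, and Lemma~\ref{algebra}~ii) applies.
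\end{proof}

\begin{lemma}\label{conic}
If $\dim W^2=5$, then $n\leq7$.
\end{lemma}

\begin{proof}
Here $R=W^2$. So $A$ is in bijection with $\Omega$, which lies on a unique conic. Five points of $A$ are linearly dependent if and only if four of their images are collinear.

Suppose $n\geq8$. If the conic is smooth, choose any seven points. Otherwise it is a pair of lines. Let $\Omega_1,\Omega_2$ be the sets of points which lie only on the first line and only on the second. Each has at least three points, for otherwise some conic would contain all points of $\Omega$ but one, against Lemma~\ref{algebra}~i). We may thus choose four points of $\Omega_1$, say, and three of $\Omega_2$.

In both cases the seven points include six of which no four are collinear. These form a circuit of dimension four. So the seven points form an essential Cayley configuration, and they contain two disjoint pairs with linearly dependent complements. For a smooth conic there is no such pair. For a pair of lines, both pairs would have to lie among the three points chosen in $\Omega_2$.
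\end{proof}

\begin{proof}[Proof of Theorem~\ref{fourfolds}]
If $\dim W^2=3$, then $W$ is a subalgebra and Lemma~\ref{algebra}~ii) applies. By Lemmas~\ref{pencil} and \ref{conic}, only the cases $n=6$ and $n=7$ remain. These are settled in \cite{rhf} and \cite{planar}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Index a basis $e_{ij}=e_{ji}$ of $\Z^6$ by the edges of the complete graph on $\{1,2,3,4\}$. Let $A_{11}$ consist of the following eleven points, placed at height one:
\begin{equation}\label{points}
o=0,\qquad q_{ij}=2e_{ij},\qquad p_i=\sum_{j\neq i}e_{ij}.
\end{equation}
Let $A_{10}=A_{11}\setminus\{p_4\}$. Both have dimension six. We check condition b) of Theorem~\ref{criterion}.

Every vector in the lattice generated by (\ref{points}) has an even sum of coordinates along each cycle of the graph. On $P$ all coordinates are non-negative, and the sum along each $4$-cycle is at most $2$. So an interior lattice point of $3P$ has positive coordinates, and its sum along each $4$-cycle is even and less than $6$. It must then be $(1,\dots,1)$, which has odd sum along a triangle. Hence there is no such point.

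The relations $2p_i+o=\sum_jq_{ij}$ form a basis of $L$. In the corresponding coordinates $\lambda_1,\dots,\lambda_4$, the Gale dual is
\begin{equation}\label{gale}
b(o)=\lambda_1+\dots+\lambda_4,\qquad b(q_{ij})=-\lambda_i-\lambda_j,\qquad b(p_i)=2\lambda_i .
\end{equation}
For $A_{10}$ we set $\lambda_4=0$ and omit $p_4$. With $\Delta$ as in (\ref{triangle}), the quadratic form $G(\ell)$ is $-2$ times
$$\Phi_\lambda(v)=\sum_{i=1}^4\lambda_i\,\Delta(v_{ij},v_{ik},v_{il}),\qquad \{i,j,k,l\}=\{1,2,3,4\}.$$
Let $\sigma_j$ be the elementary symmetric functions of $\lambda$. We claim that
\begin{equation}\label{det}
\det\Phi_\lambda=-16\,\sigma_3^2 .
\end{equation}
For $\lambda_4=0$ this follows from $\Delta(v_{i4},v_{ij},v_{ik})=(v_{i4}-v_{ij}-v_{ik})^2-4v_{ij}v_{ik}$. By symmetry, the two sides differ by $\sigma_4(\alpha\sigma_1^2+\beta\sigma_2)$ for some constants $\alpha,\beta$. The coefficient of $\lambda_4^3$ in $\det\Phi_\lambda$ is a multiple of the determinant of the ternary form $\sum_{i\leq3}\lambda_i(v_{ij}-v_{ik})^2$, where $\{i,j,k\}=\{1,2,3\}$. This form is degenerate, so $\alpha=0$. For $\lambda=(1,1,1,1)$, the matrix of $\Phi_\lambda$ is twice the identity minus the adjacency matrix of the octahedron. Its eigenvalues are $-2,2,2,2,4,4$, with product $-16\cdot4^2$. So $\beta=0$, and (\ref{det}) holds.

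Thus $A_{10}$ and $A_{11}$ are gkz-rational. If one of them were essential Cayley, its Gale dual would split into four parts with sum zero. One part would have at most two vectors. But in neither case does (\ref{gale}) contain a zero vector or two opposite vectors.

Now let $A\subset\Z^d$ be any counterexample, of dimension $2r$ and codimension $m$. Choose $\omega\in\Z^n\setminus R$ and $s\geq1$, and put
$$A^+=\{(a_i,0,\omega_i):1\leq i\leq n\}\ \cup\ \{(0,1,j):0\leq j\leq s\}\ \subset\ \Z^{d+2}.$$
For $s=1$ this is a Lawrence twist in the sense of \cite{kn}. The configuration $A^+$ has dimension $2r+2$ and codimension $m+s-1$. If $(c,k,j)$ is interior for $A^+$, then $c$ is interior for $A$ and $k\geq1$. So its height $c_0+k$ is at least $r+2$.

The relations of $A^+$ restrict onto the relations $\ell\in L$. Under the corresponding bilinear form, the indicator function of the new points is orthogonal to itself and to the first $d$ rows. Its product with the last row is $-\omega\cdot\ell$. Hence $h_{A^+}$ is a non-zero constant times $(\omega\cdot\ell)^2h_A(\ell)$, and $A^+$ is gkz-rational.

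Suppose that the row span of $A^+$ contains a subalgebra of dimension $r+2$. Deleting the points with $j\geq2$ does not change the dimension, so we may assume $s=1$. Then the Gale dual of $A^+$ is that of $A$ together with two opposite non-zero vectors, and it splits into $r+2$ parts with sum zero. Merge the parts which contain the two new vectors, and delete these vectors. This splits the Gale dual of $A$ into at least $r+1$ parts with sum zero, contrary to Lemma~\ref{algebra}~ii). So $A^+$ is again a counterexample. Iterating from $A_{10}$, we reach all $r\geq4$ and $m\geq3$.
\end{proof}

\section{Classification of rational hypergeometric functions}

The vectors $-c$ with $c$ interior are the integer points of the {\em Euler--Jacobi cone}. Differentiation moves any integer degree into this cone.

\begin{theorem}\label{unique}
Suppose that $D_A\neq1$, and let $c$ be interior. The space of rational $A$-hypergeometric functions of degree $-c$ has dimension one if $A$ is gkz-rational, and is zero otherwise.
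\end{theorem}

\begin{proof}
Let $f=p/q$ be a non-zero function in this space, written in lowest terms. By Lemma~\ref{simple}, $f$ is stable and there is a map $\DD f\to\Sm$ sending $f$ to $1_c$. The polynomial $p=qf$ is not stable, so its image $q1_c$ is zero. By Lemma~\ref{lifting}~i), $D_A$ divides $q$. Hence $A$ is gkz-rational, and the space embeds in $\BB$. By Lemma~\ref{square}~i), all its non-zero elements have the same order and proportional leading terms. So its dimension is at most one. Existence is part of Theorem~\ref{criterion}.
\end{proof}

Let $A$ be the essential Cayley configuration (\ref{Cayley}), and let $f_j(t)$ be the generic Laurent polynomial with support $A_j$. Then $D_A$ is the sparse resultant of $f_0,\dots,f_r$ \cite{rhf}. For $c=(k,a)\in\Z_{>0}^{r+1}\times\Z^r$, let $\Res(c)$ be the sum of the local residues of
$$\frac{t^a}{f_0^{k_0}\cdots f_r^{k_r}}\ \frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_r}{t_r}$$
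at the common zeros of $f_1,\dots,f_r$ in $(\C^*)^r$. It is a rational $A$-hypergeometric function of degree $-c$, and $\partial_i\Res(c)$ is a non-zero constant times $\Res(c+a_i)$. For interior $c$ it is a toric residue \cite{global,rhf}.

\begin{corollary}
Let $A$ be essential Cayley. For each interior $c$, the toric residue $\Res(c)$ spans the rational $A$-hypergeometric functions of degree $-c$. Consequently, every rational $A$-hypergeometric function has an iterated derivative which is a constant multiple, possibly zero, of a toric residue.
\end{corollary}

\begin{proof}
By Theorem~\ref{unique}, it suffices to show that $\Res(c)\neq0$. At a very general point of $\nabla_A$ the polynomials $f_1,\dots,f_r$ are generic. Their common zeros in the torus are therefore simple, and one of them, $z$, is a zero of $f_0$. Choose a Laurent polynomial $\sum\gamma_at^a$ which vanishes at all these zeros except $z$. If we vary only $f_0$, then $\sum\gamma_a\Res(\one,a)$ is a non-zero constant divided by $f_0(z)$, and so it is unbounded. Hence some $\Res(\one,a)$ has a pole along $\nabla_A$ and is stable. Since $\Z A=\Z^d$, it has a derivative which is a constant multiple of a derivative of $\Res(c)$.
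\end{proof}

\begin{example}
We return to the configuration $A_{10}$ of (\ref{points}). For $\{i,j,l\}=\{1,2,3\}$, attach the variables $x_i$, $y_i$, $z_i$ and $w$ to the points $p_i$, $q_{i4}$, $q_{jl}$ and $o$. With the columns in the order $w,x,y,z$, the matrix is
$$A_{10}=\left(\begin{array}{cccccccccc}
1&1&1&1&1&1&1&1&1&1\\
0&1&0&0&2&0&0&0&0&0\\
0&0&1&0&0&2&0&0&0&0\\
0&0&0&1&0&0&2&0&0&0\\
0&0&1&1&0&0&0&2&0&0\\
0&1&0&1&0&0&0&0&2&0\\
0&1&1&0&0&0&0&0&0&2
\end{array}\right).$$
Its Gale dual (\ref{gale}) encodes the factorial ratio
$$\frac{(2a)!\,(2b)!\,(2c)!\,(a+b+c)!}{a!\,b!\,c!\,(a+b)!\,(a+c)!\,(b+c)!}$$
of Dixon's classical summation formula. We check directly that the function $f$ in (\ref{function}) is $A_{10}$-hypergeometric. It is homogeneous, of the same degree as $1/(wx_1x_2x_3)$, so only the toric operators need attention.

We first expand the powers of $\Delta(s_1,s_2,s_3)$. From $(\partial\Delta/\partial s_1)^2=4\Delta+16s_2s_3$ we get
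\begin{multline*}
\Bigl(s_i\frac{\partial^2}{\partial s_i^2}+\bigl(\tfrac12-N\bigr)\frac{\partial}{\partial s_i}\Bigr)\Delta^N\\
=N\Delta^{N-2}\bigl(16(N-1)s_1s_2s_3+(2N-1)(s_1+s_2+s_3)\Delta\bigr).
\end{multline*}
The right-hand side does not depend on $i$. This gives two-term recurrences which determine all the coefficients of $\Delta^N$ from that of $s_1^{2N}$. Their solution is
$$\Delta^N=\sum_k\gamma(k)\prod_{i=1}^3s_i^{N-k_i},\qquad
\gamma(k)=(-4)^N\,N!\,\prod_{i=1}^3\frac{(1/2)_{k_i}}{(N-k_i)!}.$$
Here $k\in\Z^3$ satisfies $k_1+k_2+k_3=N$ and $k_i\leq N$, and $(1/2)_j=\Gamma(j+1/2)/\Gamma(1/2)$ for all $j\in\Z$. Expanding $f$ in powers of $1/w$, we obtain
$$f=\sum_{N\geq0}\ \sum_k\gamma(k)\,w^{-N-1}\prod_{i=1}^3x_i^{-2k_i-1}\,y_i^{k_i}\,z_i^{N-k_i}.$$
The equation $\partial_{x_1}^2\partial_wf=\partial_{y_1}\partial_{z_2}\partial_{z_3}f$ now reads
\begin{multline*}
-(N+1)(2k_1+1)(2k_1+2)\,\gamma(k)\\
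=(k_1+1)(N+1-k_2)(N+1-k_3)\,\gamma(k+e_1),
\end{multline*}
where $\gamma$ is zero outside the range of summation. This is immediate from the formula for $\gamma$. Two more equations follow by symmetry.

The three corresponding relations form a $\Z$-basis of $\LL$. So, for any toric operator $U$, some monomial in the derivatives annihilates $Uf$. The denominator $D$ in (\ref{function}) is linear in $w$ with coprime coefficients, hence irreducible, and it involves all ten variables. If $Uf$ were not zero, it would have a pole along $D=0$, because its total degree is negative. All its derivatives would then have such a pole as well. Hence $Uf=0$.

Thus $f$ is hypergeometric. Since $D$ involves all the variables, it is the discriminant of $A_{10}$. Together with the absence of opposite vectors in (\ref{gale}), this disproves \cite[Conjecture~1.3]{rhf} without the use of Theorem~\ref{criterion}.
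\end{example}

\end{document}
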